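\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}

\title[Porous medium equation with a drift]{Porous Medium Equation with a Drift: A Density Criterion for Smoothness of the Free Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider local solutions of the porous medium equation with a smooth drift, near free boundary points that are not simply carried along by the drift. We prove that the free boundary is $C^\infty$ near such a point, with non-degenerate pressure, if and only if the zero set has positive upper density there. No monotonicity, flatness or gradient bound is assumed. The singular points form a set of dimension at most $d-1$, and in the plane there are none at almost every time. To our knowledge these results are new without drift as well. As an application, traveling waves in shear flows have smooth free boundaries.
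\end{abstract}

\maketitle

\section{Introduction}

Let $m>1$, let $\mathcal O\subset\R^d\times\R$ be open and let $b\in C^\infty(\mathcal O;\R^d)$. We study non-negative solutions of
\begin{equation}\label{main}
\varrho_t=\Delta\varrho^m+\nabla\cdot(\varrho\, b)\quad\text{in }\mathcal O
\end{equation}
and their \emph{free boundary} $\Gamma:=\mathcal O\cap\partial\{\varrho>0\}$. The pressure $u=\frac m{m-1}\varrho^{m-1}$ satisfies
\begin{equation}\label{pres}
u_t=(m-1)u\,(\Delta u+\nabla\cdot b)+|\nabla u|^2+b\cdot\nabla u .
\end{equation}
Formally, $\Gamma$ is transported by the \emph{streamlines} $\dot\xi=-b(\xi,t)$ and advances relative to them with speed $|\nabla u|$.

Two obstructions to regularity are well known. The free boundary may wait on a streamline, and then corners can persist. Also, parts of it may collide, as when a hole in the support closes. We show that away from the first phenomenon there is only one kind of singularity: the zero set has collapsed to a thin set.

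\begin{definition}\label{def}
A point $(x_0,t_0)\in\Gamma$ is \emph{of type two} if the streamline through it lies outside the support of $u(\cdot,t_1)$ at some time $t_1<t_0$. It is \emph{regular} if, in a neighborhood of it, $\Gamma$ is a $C^\infty$ hypersurface with $\{u>0\}$ on one side, $u$ is $C^\infty$ up to $\Gamma$ from that side, and $\nabla u\ne0$ on $\Gamma$. The set of points of type two that are not regular is denoted by $\Sigma$.
\end{definition}

The name is taken from Kim and Zhang \cite{KZ}, whose points of type two are of type two in our sense. For the Cauchy problem with $b=0$, every free boundary point outside the initial support is of type two. If the initial pressure grows at least like a power less than two of the distance to the boundary of its support, then all points of $\Gamma$ are of type two \cite[Theorem 1.2]{KZ}.

\medskip
\textbf{Literature}
\medskip

We begin with $b=0$, for which \cite{V} is a general reference. Using the estimate of Aronson and B\'enilan \cite{AB}, Caffarelli and Friedman \cite{CF} proved that outside the initial support $\Gamma$ is a H\"older graph $t=S(x)$. Caffarelli, V\'azquez and Wolanski \cite{CVW} obtained Lipschitz continuity for large times and for non-degenerate initial data, and Caffarelli and Wolanski \cite{CW} obtained $C^{1,\alpha}$ regularity for non-degenerate Lipschitz solutions. Smoothness under non-degeneracy assumptions is due to Daskalopoulos and Hamilton \cite{DH} and to Koch \cite{Ko}. The focusing solutions \cite{AG} show that $u$ need not be Lipschitz.

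Kienzler, Koch and V\'azquez \cite{KKV} proved that solutions close to a planar wave are smooth. They conjectured that it is enough for $u$ to be monotone in an open cone of spatial directions. This conjecture was recently proved by Liu, Wang and Zhou \cite{LWZ}, whose theorem is the strongest local criterion we know of for $b=0$.

With a drift, Kim and Zhang \cite{KZ} proved that $\Gamma$ is $C^{1,\alpha}$ near points of type two under three hypotheses: cone monotonicity, a lower bound on $\Delta u$, and an inequality $u_t\le A(\partial_eu+u+1)$, where $e$ is the axis of the cone. For higher regularity in one dimension see \cite{Z}. The work \cite{KZ} was motivated by the traveling waves in shear flows constructed by Monsaingeon, Novikov and Roquejoffre \cite{MNR}, who left open the non-degeneracy and regularity of their free boundaries. The computations in \cite{M} suggested corners when $m<2$.

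Our model is the theory of the obstacle and Stefan problems. There Caffarelli \cite{C77} characterized regular points by the density of the zero set, and the singular set has been studied in great detail by Figalli, Ros-Oton and Serra \cite{FRS1,FRS2}. We are not aware of a counterpart for the porous medium equation.

\medskip
\textbf{Main results and ideas of the proofs}
\medskip

Near a point $(x_0,t_0)$ of type two, label each streamline by its position $y$ at time $t_0$. The \emph{arrival time} $S(y)$ is the last time at which $u$ vanishes on that streamline. Our first result is that the speed of the free boundary never degenerates.

\begin{theorem}\label{T1} {\rm[Theorem \ref{bern}, Corollary \ref{lip}]}
Near a point of type two, $\Gamma$ is the graph $t=S(y)$, the function $S$ is Lipschitz, and $u\ge c\,(t-S(y))_+$ for some $c>0$.
\end{theorem}

The central step is a semiconcavity estimate.

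\begin{theorem}\label{T2} {\rm[Theorem \ref{semi}]}
Near a point of type two there is $\kappa>0$ such that, for every $\e>0$,
\[
S(y+h)+S(y-h)-2S(y)\le C_\e|h|^{2-\e}+C_\e|h|^\kappa\,|S(y+h)-S(y-h)| .
\]
\end{theorem}

It leads to our main theorem.

\begin{theorem}\label{T3}
Let $u$ solve \eqref{pres} and let $(x_0,t_0)\in\Gamma$ be of type two. Then $(x_0,t_0)$ is regular if and only if
\begin{equation}\label{dens}
\limsup_{r\to0}\frac{|\{u(\cdot,t_0)=0\}\cap B_r(x_0)|}{|B_r|}>0 .
\end{equation}
If it is not regular, there are $C,\beta>0$ such that for all small $r$ the set $\{u(\cdot,t_0)=0\}\cap B_r(x_0)$ lies between two parallel hyperplanes at distance $Cr^{1+\beta}$.
\end{theorem}

Condition \eqref{dens} concerns one point at one time. It follows from cone monotonicity, and also from the Lipschitz regularity of the zero set at the single time $t_0$. Thus, for smooth drifts, Theorem \ref{T3} raises the conclusion of \cite[Theorem 1.4]{KZ} to $C^\infty$ and replaces its three hypotheses by a condition that is also necessary. For $b=0$ it contains \cite[Theorem 1.1]{LWZ}. (A solution given only up to time $t_0$ can be continued in a smaller ball by solving a Dirichlet problem.)

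Without any geometric hypothesis, the singular set is small.

\begin{theorem}\label{T4}
The set $\Sigma$ is relatively closed among the points of type two and has Hausdorff dimension at most $d-1$. If $d\le2$, the set of times $t$ for which $\Sigma_t:=\{x:(x,t)\in\Sigma\}$ is nonempty has dimension at most $(d-1)/2$. If $d\ge3$, then $\Sigma_t$ has dimension at most $d-3$ for almost every $t$.
\end{theorem}

Finally we answer the question of \cite{MNR}.

\begin{theorem}\label{T5} {\rm[Theorem \ref{wave}]}
For smooth shear flows, the traveling waves of \cite{MNR} have $C^\infty$ free boundaries and non-degenerate pressure. In particular they have no corners.
\end{theorem}

Theorem \ref{T3} fails at points that are not of type two, and the bound $d-1$ is attained; see Section \ref{s7}. We do not know whether Theorem \ref{T2} holds with $\e=0$, or whether $\Sigma_t$ is empty for almost every $t$ when $d=3$. We have not tried to minimize the regularity of $b$, which in \cite{KZ} is $C^{3,1}_{x,t}$.

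Theorem \ref{T1} comes from a Bernstein argument for the ratio of $|\nabla u|$ to the material derivative of $u$. It starts from a local Aronson--B\'enilan inequality, obtained as in Lu, Ni, V\'azquez and Villani \cite{LNVV}.

To explain Theorem \ref{T2}, let $b=0$. Where the solution is initially zero, $w=\int\varrho^m\,dt$ solves the dual equation $w_t=(\Delta w)^m$. This equation is convex, so an average of two translates of $w$ is a supersolution, and we compare it with $w$ in the manner of the concavity maximum principle \cite{Kor}. A small time shift absorbs the errors caused by localization. With a drift the dual equation acquires nonlocal terms, which do not vanish on the zero set. We remove their Taylor polynomial at the point under study, and the time shift then absorbs what is left at every scale. This is the main difficulty of the paper.

Once $S$ is semiconcave, either it has a critical point and the zero set is thin, or $\Gamma$ is a Lipschitz graph in space moving with bounded speed. In the second case we classify blow-ups with a barrier modeled on \cite{C78}, and conclude in the hodograph variables of \cite{DH,Ko}.

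\section{Preliminaries}\label{s2}

\noindent$\circ$ \textbf{Notation.}
\begin{itemize}
\item $\mu:=m-1$, $\gamma:=1/\mu$, $q:=2\gamma+2$ and $\kappa_0:=\frac12\min\{\gamma,1\}$.
\item $v:=\varrho^m$. Thus $\varrho$ and $v$ are constant multiples of $u^\gamma$ and $u^{\gamma+1}$.
\item $D_t:=\partial_t-b\cdot\nabla$ and $\hat\nabla:=(\nabla,\partial_t)$.
\item The constants $c,C>0$ may depend on $d$, $m$, $b$, on the cylinder fixed in \eqref{setting} and on the supremum of $u$ there. They are uniform in the points and scales under consideration.
\end{itemize}

\medskip
\noindent$\circ$ \textbf{Solutions and their approximation.}
\medskip

A solution is a continuous function $\varrho\ge0$ with $\nabla\varrho^m\in L^2_{\rm loc}$ that satisfies \eqref{main} in distributions. It is smooth where it is positive, with the usual interior estimates. We quote two standard facts.

\begin{lemma}[\cite{DiB,KZ18,HZ}]\label{holder}
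If $u+|b|+|\nabla b|\le M$ in $B_2\times(-2,0]$, then $\varrho$, $u$ and $v$ have $C^\alpha$ norm at most $C$ in $B_1\times(-1,0]$, where $\alpha\in(0,1)$ and $C$ depend only on $d,m,M$.
\end{lemma}

\begin{lemma}[{\cite[Section 2]{KZ}, \cite[Section 9.3]{V}}]\label{approx}
Let $\varrho$ be a solution near $\overline B\times[t_1,t_2]$, where $B$ is a ball. The solutions $\varrho_j$ with data $\varrho+1/j$ on the parabolic boundary are positive, uniformly bounded and smooth in $B\times(t_1,t_2]$, and they converge locally uniformly to $\varrho$.
\end{lemma}

If $\xi$ is a streamline, then $u(x+\xi(t),t)$ is a solution with drift $b(x+\xi(t),t)-b(\xi(t),t)$, which vanishes at $x=0$. We call this the \emph{frame} of $\xi$. Also, $\tau R^{-2}u(Rx,\tau t)$ is a solution with drift $\tau R^{-1}b(Rx,\tau t)$.

\begin{lemma}\label{finite}
Let $\xi$ be a streamline. Suppose that $u(\cdot,t_1)=0$ in $B_\ell(\xi(t_1))$ and that $u(\cdot,t)\le M$ in $B_\ell(\xi(t))$ for $t_1\le t\le t_2$. If $t_2-t_1\le c\min\{1,\ell^2/M\}$, then $u(\xi(t),t)=0$ for $t_1\le t\le t_2$.
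\end{lemma}

\begin{proof}
Work in the frame of $\xi$. Let $A'=C(A^2+A)$ and $A(t_1)=M/\ell^2$, so that $A$ is finite on $[t_1,t_2]$. For $C$ and then $\lambda$ large, and any $\e>0$, the function $A(t)|x|^2+\e e^{\lambda t}$ is a positive strict supersolution of \eqref{pres}. It exceeds $u$ on the parabolic boundary. It cannot touch $u$, since $u$ would be smooth at the contact point. Let $\e\to0$.
\end{proof}

\noindent$\circ$ \textbf{The local setting.}
\medskip

Fix a point of type two. Pass to the frame of its streamline and move the point to $(0,0)$. By Lemma \ref{finite} there are $r_0\in(0,1)$ and $T>T_0>0$ such that, with $I:=[-T-T_0,T_0]$, the solution is defined near $\overline B_{r_0}\times I$ and
\begin{equation}\label{setting}
b(0,t)=0,\qquad u=0\ \text{ in }B_{r_0}\times[-T-T_0,-T+T_0].
\end{equation}
We keep this setting in Sections \ref{s3}--\ref{s6}. Let $X(y,\cdot)$ be the streamline with $X(y,0)=y$, and put
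\[
U(y,t):=u(X(y,t),t).
\]
For $y$ near $0$ the maps $X(\cdot,t)$, $t\in I$, are uniformly bi-Lipschitz. Hence Lemma \ref{finite} also holds for $U$ and balls of labels.

\section{Non-degeneracy of the pressure}\label{s3}

\begin{theorem}\label{bern}
There are $\Lambda,K>0$ and $r>0$ such that the approximations of Lemma \ref{approx} in $B_{r_0}\times I$ satisfy, in $B_r\times I$,
\begin{equation}\label{bern1}
N:=D_tu+\Lambda u\ge\tfrac12|\nabla u|^2+u\qquad\text{and}\qquad|\nabla u|\le KN .
\end{equation}
\end{theorem}

\begin{proof}
In this proof $u$ denotes an approximation. It is constant at the initial time $t_-:=-T-T_0$, and so it is smooth up to that time. Let $p=\Delta u$. We use the commutation rules
\[
D_tu_i=\partial_iD_tu+\partial_ib\cdot\nabla u,\qquad D_tp=\Delta D_tu+2\partial_ib^j\,u_{ij}+\Delta b\cdot\nabla u .
\]

\emph{Step 1.} Let $Y=|\nabla u|^2/u$ and $\calL_1=D_t-\mu u\Delta-2m\nabla u\cdot\nabla$. Differentiating \eqref{pres} and using $|\nabla u|\le C(1+Y)$, we find
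\begin{align*}
\calL_1p&=\mu p^2+2|\nabla^2u|^2+O(|\nabla^2u|+Y+1),\\
\calL_1Y&=2\mu Yp-2\mu|\nabla^2u|^2+Y^2+O(Y+1).
\end{align*}
Therefore $F:=-p-Y/(2\mu)$ satisfies
\[
\calL_1F=-\mu F^2-|\nabla^2u|^2-\frac{Y^2}{4\mu}+O(|\nabla^2u|+Y+1)\le-\mu F^2-\frac{Y^2}{8\mu}+C .
\]
Take $\chi\in C_c^\infty(B_{r_0};[0,1])$ with $\chi=1$ in $B_{r_0/2}$. Since $F=0$ at time $t_-$, a positive maximum of $\chi^2F$ occurs at a later time. There $\chi\nabla F=-2F\nabla\chi$ and $\calL_1(\chi^2F)\ge0$, which gives
\[
(\chi^2F)^2+(\chi^2Y)^2\le C+C\chi^2F\,\big(1+\sqrt{\chi^2Y}\big).
\]
Hence $\chi^2F\le C$. In view of \eqref{pres}, the first inequality in \eqref{bern1} holds in $B_{r_0/2}\times I$, and there $u|p|\le CN$.

\emph{Step 2.} Let $g=|\nabla u|$ and $Q=g/N$. By Step 1,
\begin{equation}\label{bern2}
g\le2/Q,\qquad u\le2/Q^2,\qquad u/g\le1/Q .
\end{equation}
Where $g>0$, put $H^2=|\nabla^2u|^2-|\nabla g|^2$. In a frame with last vector $\nabla u/g$ we have $H^2=\sum_{i<d}\sum_ju_{ij}^2$, so $|\nabla^2u|\le C(H+|p|)$. Let $\calL_0=D_t-\mu u\Delta-2\nabla u\cdot\nabla$ and $\calL=\calL_0-\mu(p+\nabla\cdot b)$. Differentiating \eqref{pres} gives
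\[
\calL u_i=O(g+u),\qquad\calL D_tu=O(u|\nabla^2u|+N),\qquad\calL u=-g^2-\mu up .
\]
Consequently $\calL g\le-\mu uH^2/g+C(g+u)$ and $|\calL N|\le C(N+uH)$. It follows that
\begin{equation}\label{bern3}
\calL_0\log Q\le-\mu\frac{uH^2}{g^2}+C\Big(1+\frac ug+\frac{uQH}g\Big)+\mu u\big(|\nabla\log g|^2-|\nabla\log N|^2\big).
\end{equation}

Let $\zeta=\big((r_0/2)^2e^{-2\|\nabla b\|_\infty(t-t_-)}-|x|^2\big)_+$. Since $b(0,t)=0$, we have $D_t\zeta\le0$ where $\zeta>0$. Consider a maximum point of $e^{-At}\zeta Q$, and suppose that $\zeta Q>1$ there. Then $t>t_-$ and $\nabla\log N=\nabla\log g+\nabla\log\zeta$. By \eqref{bern2}, $g\le2\zeta$ and $u\le2\zeta^2$, so that $\calL_0\log\zeta\le C$. The last term of \eqref{bern3} is at most
\[
\frac{Cu(H+|p|)}{g\zeta}\le\frac\mu2\frac{uH^2}{g^2}+\frac{Cu}{\zeta^2}+\frac C{\zeta Q}\le\frac\mu2\frac{uH^2}{g^2}+C .
\]
Likewise $CuQH/g\le\frac\mu2uH^2/g^2+C$, because $uQ^2\le2$. Altogether $A\le\calL_0\log(\zeta Q)\le C$, which is false for large $A$. So $\zeta Q\le1$ at the maximum point, and $\zeta Q\le e^{A|I|}$ everywhere.
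\end{proof}

\begin{corollary}\label{lip}
There are $L,r_1>0$ such that for $y,y'\in B_{r_1}$ and $t<t'$ in $I$,
\begin{align}
U(y,t)&\le e^{\Lambda(t'-t)}U(y',t')\qquad\text{if }L|y-y'|\le t'-t,\label{cone}\\
U(y,t)&\le C\,U(y',t')+C\frac{|y-y'|^2}{t'-t}.\label{hopf}
\end{align}
In $B_{r_1}\times I$ we have $\{U>0\}=\{t>S(y)\}$, where $S$ is $L$-Lipschitz and $S(0)=0$. Near $(0,0)$,
\begin{equation}\label{lower}
U(y,t)\ge c\,(t-S(y))_+ .
\end{equation}
\end{corollary}

\begin{proof}
Let $y(\cdot)$ be the affine path from $(y,t)$ to $(y',t')$. For the approximations,
\[
\frac d{ds}U(y(s),s)+\Lambda U\ge N-C|\dot y|\,|\nabla u| .
\]
By \eqref{bern1} the right side is non-negative if $|\dot y|\le1/L$, and it is always at least $-C|\dot y|^2$. Integrating and passing to the limit gives \eqref{cone} and \eqref{hopf}. Since $(0,0)\in\Gamma$, \eqref{cone} shows that $U(0,t)>0$ exactly when $t>0$. The assertions on $S$ follow from \eqref{cone} as well, after we shrink $r_1$ so that $Lr_1\le T_0/10$.

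Let $s=t-S(y)>0$ be small and $\ell=s/(2L)$. Then $U=0$ in $B_\ell(y)$ at time $S(y)-s/2$. By \eqref{cone}, $U\le CU(y,t)$ in this ball until time $S(y)+s/2$. If $U(y,t)<cs$, Lemma \ref{finite} gives $U(y,S(y)+s/2)=0$, a contradiction.
\end{proof}

\section{Semiconcavity of the arrival time}\label{s4}

\begin{theorem}\label{semi}
There are $\kappa,r_2>0$ such that for every $\e>0$, whenever $y\pm h\in B_{r_2}$,
\begin{equation}\label{three}
S(y+h)+S(y-h)-2S(y)\le C_\e|h|^{2-\e}+C_\e|h|^\kappa\,|S(y+h)-S(y-h)| .
\end{equation}
\end{theorem}

The proof takes up this section. Choose $r,r_2>0$ so that for $|y|\le r_2$ and $t\in I$ every point of $B_{20r}(X(y,t))$ has its label in $B_{r_1}$. Let $\alpha$ be a H\"older exponent given by Lemma \ref{holder}, valid for $u$ and for the rescalings below, which are bounded in terms of the constants in Corollary \ref{lip}. Fix $0<\e\le\alpha/4$. Constants may now depend on $\e$.

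Given $y_0\pm h\in B_{r_2}$ with $h\ne0$, let
\[
t_0=S(y_0),\qquad k=\tfrac12\big(S(y_0+h)-S(y_0-h)\big),\qquad\theta=|h|^2+|k|\,|h|^\alpha .
\]
Note that $|k|\le L|h|$. We will show that, for a suitable constant $A_0$ and all small $h$, it is impossible that
\begin{equation}\label{contra}
\tfrac12\big(S(y_0+h)+S(y_0-h)\big)>t_0+\sigma_0,\qquad\text{where }\sigma_0:=A_0\theta^{1-\e}.
\end{equation}
Since $\theta^{1-\e}\le\theta|h|^{-2\e}$, this gives \eqref{three} with $\kappa=\alpha/2$ and $2\e$ in place of $\e$. For $h$ bounded away from zero, \eqref{three} is trivial. So assume \eqref{contra}. Then $\sigma_0\le L|h|$, and this is the only information on $\sigma_0$ that enters the constants before Section \ref{s43}.

\subsection{A family of translates}

For $|s|\le1$, $|x|<20r$ and $-T\le t\le\sigma_0$, define
\[
\varrho^s(x,t)=\varrho\big(x+X(y_0+sh,\,t_0+sk+t),\ t_0+sk+t\big),
\]
and define $u^s$ and $v^s$ accordingly. These are solutions that vanish for $t$ near $-T$, and we extend them by zero to earlier times. Their drifts $b^s$ vanish at $x=0$, and $\partial_s^jb^s=O(|h|^j)$ for $j\le2$, together with all derivatives. By the chain rule and \eqref{main},
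\begin{equation}\label{ds}
\partial_s\varrho^s=k\Delta v^s+\nabla\cdot(\varrho^s\beta^s),
\end{equation}
with smooth fields such that $\beta^s=O(|h|)$ and $\partial_s\beta^s=O(|h|^2)$, together with all derivatives.

On the axis $x=0$, the solution $u^0$ vanishes up to time $0$, and $u^{\pm1}$ vanish beyond time $\sigma_0$ by \eqref{contra}. Every $u^s$ vanishes there up to time $-2L|h|$. For $t\in[-T,0)$ write $\tau=|t|$. By \eqref{cone} and \eqref{hopf},
\begin{equation}\label{maj}
u^s(x,t')\le C|x|^2/\tau,\qquad\text{and}\qquad u^s(x,t')=0\ \text{ if }|x|\le c\tau .
\end{equation}
This holds for $s=0$ and $t'\le t$, and for $s=\pm1$ and $t'\le t+\sigma_0$. If $\tau\ge C_1|h|$ with $C_1$ large, it holds for all $s$ and $t'\le t/2$.

Let $\sigma:[-T,0]\to[0,\sigma_0]$ be a non-decreasing $C^1$ function with $\sigma(-T)=0$, to be chosen. For a family $F^s$ put
\[
\overline F(t)=\tfrac12\big(F^{1}(t+\sigma(t))+F^{-1}(t+\sigma(t))\big),\qquad[F](t)=F^0(t)-\overline F(t),
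\]
and let $[F]_0$ be the same difference with $\sigma=0$. We also set
\[
E=[b\varrho]-b^0[\varrho],\qquad\nu=\min\{1,\theta/\tau^2\},\qquad W=\nu^{1-\e}+\min\{1,\sigma/\tau\}.
\]
For $0<\ell\le R\le4r$, an \emph{$(\ell,R)$-bump} is a smooth function $\chi$, supported in $B_R$ and in some ball of radius $\ell$, with $|\nabla^j\chi|\le\ell^{-j}$ for $0\le j\le3$.

\begin{lemma}\label{bump}
For every $(\ell,R)$-bump $\chi$ and every $t\in[-T,0)$,
\begin{equation}\label{b1}
\ell^{2-d}\Big|\int\chi\,[\varrho]\Big|+\ell^{1-d}\Big|\int\chi E\Big|\le C\,(\ell/R)^\e R^q\tau^{-\gamma}\,W,
\end{equation}
and the left side vanishes if $R\le c\tau$. Moreover,
\begin{equation}\label{b2}
\ell^{2-d}\Big|\int\chi\,[\varrho]_0\Big|\le C\min\{\ell^2,\theta\}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{maj} we may assume $R\ge c\tau$. Let $M=R^2/\tau$, so that $R^q\tau^{-\gamma}=R^2M^\gamma$. Since $\varrho^0,\overline\varrho\le CM^\gamma$ and $|E|\le CRM^\gamma$ in $B_R$, the left side of \eqref{b1} is at most $C(\ell/R)R^2M^\gamma$. This proves \eqref{b1} if $\theta\ge\tau^2/C_1^2$. So assume that $\nu=\theta/\tau^2\le C_1^{-2}$. Then $\tau\ge C_1|h|$ and $\sigma\le\tau$.

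In the variables $(x/R,t'/\tau)$, the functions $u^s/M$ are bounded solutions with bounded drift. Also $u^s(x,t')=u^0(x+O(|h|),t'+sk)$. Let $\omega=(|h|/\tau)^\alpha$. By Lemma \ref{holder}, for $x\in B_R$ and $t'\in[t,t+\sigma_0]$, the oscillations in $s$ of $\varrho^s$ and $v^s$ are at most $CM^\gamma\omega$ and $CM^{\gamma+1}\omega$. Put
\[
\lambda^2:=|h|^2+\omega|k|M\le CR^2\nu .
\]
The oscillation bound and \eqref{ds} give, at these times,
\begin{equation}\label{first}
\Big|\int\chi\,(\varrho^s-\varrho^{s'})\Big|\le C\ell^dM^\gamma\min\Big\{\omega,\ \frac{|h|}\ell+\frac{|k|M}{\ell^2}\Big\}\le C\ell^{d-1}M^\gamma\lambda .
\end{equation}
This uses only two derivatives of $\chi$. Next consider
\[
\frac d{ds}\int\chi\varrho^s=k\int v^s\Delta\chi-\int\varrho^s\,\beta^0\cdot\nabla\chi-\int\varrho^s\,(\beta^s-\beta^0)\cdot\nabla\chi .
\]
We apply \eqref{first} to the middle term. The oscillation in $s$ of the right side is then at most $C\ell^{d-2}M^\gamma(\omega|k|M+|h|\lambda+|h|^2\ell)$. Therefore
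\begin{equation}\label{second}
\ell^{2-d}\Big|\int\chi\,[\varrho]_0\Big|\le CM^\gamma\min\{\ell^2,\lambda^2\}\le CR^2M^\gamma\min\{\ell/R,\nu\}.
\end{equation}

We turn to the time shift. Since $\int\Delta\chi=0$, we may subtract a constant from $v^{\pm1}$ in the weak formulation. Lemma \ref{holder} then gives, on $[t,t+\sigma_0]$,
\[
\Big|\frac d{dt'}\int\chi\varrho^{\pm1}\Big|\le C\ell^{d-2}(\ell/R)^\alpha M^{\gamma+1}+C\ell^{d-1}RM^\gamma\le C\ell^{d-2}(\ell/R)^\alpha R^2M^\gamma/\tau .
\]
So replacing $[\varrho]_0$ by $[\varrho]$ in \eqref{second} costs at most $C(\ell/R)^\alpha R^2M^\gamma\sigma/\tau$.

Finally, let $\dot b=\partial_sb^s(\cdot,t)|_{s=0}$, which is $O(|h|\,|x|)$. In $B_R$,
\[
E=-\tfrac12\,\dot b\,(\varrho^1-\varrho^{-1})(\cdot,t+\sigma)+O\big((|h|^2+\sigma)RM^\gamma\big).
\]
Using \eqref{first} for $\chi\dot b$, and $|h|\le C\sqrt\nu$, we get
\[
\ell^{1-d}\Big|\int\chi E\Big|\le CRM^\gamma\big(|h|\min\{\ell,\lambda\}+(|h|^2+\sigma)\ell\big)\le CR^2M^\gamma\big(\min\{\ell/R,\nu\}+\sigma\ell/R\big).
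\]
Since $\min\{\ell/R,\nu\}\le(\ell/R)^\e\nu^{1-\e}$, this proves \eqref{b1}.

For \eqref{b2}, repeat the derivation of the first inequality in \eqref{second} with the unscaled bounds for $u$, that is, with $M=1$ and $\omega=|h|^\alpha$. Then $\lambda^2=\theta$.
\end{proof}

\subsection{The potentials}

Let $G$ be the fundamental solution of the Laplacian, with $\Delta G=\delta_0$. Fix $\eta\in C_c^\infty(B_{3r})$ with $\eta=1$ in $B_{2r}$, and define
\[
f^s=G*\nabla\cdot(\eta\,b^s\varrho^s),\qquad\phi^s(x,t)=\int_{-T}^t(v^s+f^s)(x,t')\,dt' .
\]
Integrating \eqref{main} in time shows that $\Delta\phi^s=\varrho^s$ in $B_{2r}$. So $\phi^s$ is $C^2$ in $x$ and $C^1$ in $t$ there. The equation for $\eta\varrho^s$ gives $\phi^s=G*(\eta\varrho^s)+H^s$ in $B_{2r}$, where $H^s$ is the harmonic function
\[
H^s(x,t)=-\int_{-T}^t\!\int\Big(v^s\,(G\Delta\eta+2\nabla_yG\cdot\nabla\eta)-G\varrho^s\,b^s\cdot\nabla\eta\Big)\,dy\,dt',\qquad G=G(x-y).
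\]

For $x\in B_{3r/2}$, a translation of the variables puts this in the form $\int_{-\infty}^{t+sk}\int(a_1v^0+a_2\varrho^0)\,dy\,dt'$, with smooth kernels satisfying $\partial_s^ja_i=O(|h|^j)$. As $v^0$ and $\varrho^0$ are $C^\alpha$, the oscillation in $s$ of $\partial_sH^s$ is at most $C(|k|^{1+\alpha}+|h|^2)\le C\theta$. Also $|\partial_tH^s|\le C$. Hence
\begin{equation}\label{harm}
|[H]|\le C(\theta+\sigma)\quad\text{in }B_{3r/2},
\end{equation}
and $|[H]_0|\le C\theta$. The function $\eta\,G(x-\cdot)$ is a sum of bumps, a bounded number for each dyadic $\ell$, with coefficients $O(\ell^{2-d}(1+|\log\ell|))$. So \eqref{b2} gives $|[\phi]_0|\le C\theta^{1-\e}$. Since $|\partial_t\phi^s|\le C$,
\begin{equation}\label{macro}
|[\phi]|\le C(\theta^{1-\e}+\sigma)\quad\text{in }\overline B_r .
\end{equation}

Let $n$ be the integer with $n<q\le n+1$. Let $\calT$ denote the Taylor polynomial of degree $n$ in $x$ at $x=0$. For $s=0,\pm1$, at the times that occur in $[\,\cdot\,]$, the density $\varrho^s$ vanishes near $x=0$. So $\calT\phi^s$ is a harmonic polynomial and $\partial_t\calT\phi^s=\calT f^s$. Define
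\[
Z:=[\phi-\calT\phi],\qquad\tilde f^s:=f^s-\calT f^s .
\]
Then $Z(0,t)=0$ and $Z(\cdot,-T)=0$, and in $\overline B_r\times[-T,0)$
\begin{equation}\label{Z}
\Delta Z=\varrho^0-\overline\varrho,\qquad Z_t=v^0-(1+\sigma')\,\overline v+b^0\cdot\nabla Z+\calE ,
\end{equation}
where $\calE:=[\tilde f]-b^0\cdot\nabla Z-\sigma'\overline{\tilde f}$.

\begin{lemma}\label{error}
For $|x|\le r$ we have $|\tilde f^0|+|\overline{\tilde f}|\le C|x|^q\tau^{-\gamma-\e}$ and
\begin{equation}\label{err}
|\calE|\le C|x|^q\tau^{-\gamma-\e}\,(W+\sigma').
\end{equation}
For $|x|=r$, the function $\partial_t[\calT\phi]$ also obeys the bound \eqref{err}.
\end{lemma}

\begin{proof}
Let $K_0(x,y)=\calT G(x-y)$, $K=G(x-y)-K_0$ and $K'=b^0(x,t)\cdot\nabla_xK+b^0(y,t)\cdot\nabla_yK$. Then $\tilde f^s=-\int\eta\,\varrho^sb^s\cdot\nabla_yK\,dy$, and
\begin{equation}\label{Eform}
\calE=-\int\eta\,\big(K'[\varrho]+\nabla_yK\cdot E\big)\,dy-b^0\cdot\nabla(1-\calT)[H]-\sigma'\overline{\tilde f}.
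\end{equation}
The contribution of $G(x-y)$ to $K'$ is $(b^0(x,t)-b^0(y,t))\cdot\nabla G(x-y)$, and its $y$-derivatives of order $j$ are $O(|x-y|^{2-d-j})$. Recall that $b^0(0,t)=0$. For $|y|\le2|x|$, the contribution of $K_0$ has derivatives $O(|x|^n|y|^{2-d-n-j})$. For $|y|\ge2|x|$, Taylor's formula gives $\nabla_y^jK'=O(|x|^{n+1}|y|^{1-d-n-j})$. The kernel $\nabla_yK$ obeys the same bounds with $j+1$ in place of $j$.

A dyadic partition of unity around $y=0$ and $y=x$ therefore writes $\eta K'$ as $\sum a_i\ell_i^{2-d}\chi_i$, and each component of $\eta\nabla_yK$ as $\sum a_i\ell_i^{1-d}\chi_i$. Here $\chi_i$ is an $(\ell_i,R_i)$-bump, and the terms are of two kinds:
\begin{itemize}
\item[(i)] for each dyadic $R$, boundedly many with $\ell_i\sim R_i\sim R$ and $|a_i|\le C\min\{(|x|/R)^n,(|x|/R)^{n+1}\}$;
\item[(ii)] for each dyadic $\ell\le|x|$, boundedly many with $\ell_i\sim\ell$, $R_i\sim|x|$ and $|a_i|\le C$.
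\end{itemize}
Since $n<q\le n+1$,
\[
\sum_{R_i\ge c\tau}|a_i|\,(\ell_i/R_i)^\e R_i^q\le C|x|^q(1+|\log\tau|)\le C|x|^q\tau^{-\e}.
\]
With \eqref{b1}, this bounds the integral in \eqref{Eform}. It also bounds $\tilde f^s$, because $\ell^{1-d}|\int\chi\,b^s\varrho^s|\le C(\ell/R)R^q\tau^{-\gamma}$ by \eqref{maj}. As $[H]$ is harmonic, \eqref{harm} shows that the remaining term in \eqref{Eform} is $O((\theta+\sigma)|x|^{n+1})$. Since $\theta+\sigma\le CW$, we obtain \eqref{err}.

Lastly,
\[
\partial_t[\calT\phi]=-\int\eta\,\nabla_yK_0\cdot\big(b^0[\varrho]+E-\sigma'\,\overline{b\varrho}\big)\,dy .
\]
When $|x|=r$, the kernels $\eta\,b^0\cdot\nabla_yK_0$ and $\eta\nabla_yK_0$ are sums of terms of kind (i), and the same argument applies.
\end{proof}

\subsection{Proof of Theorem \ref{semi}}\label{s43}

With large constants $C_0$ and $A$, chosen in this order, let
\[
g(t)=Ae^{A(t+T)}\min\{\tau^{1+\kappa_0},\ \theta^{1-\e}\tau^\e\},\qquad\Psi(x,t)=g(t)\,|x|^q\tau^{-\gamma-1},\qquad\sigma'=C_0\,g/\tau .
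\]
Then
\begin{equation}\label{sig}
\sigma(t)\le C_0Ae^{A(t+T)}\theta^{1-\e}\int_0^\infty e^{-As}s^{\e-1}ds=CA^{1-\e}e^{A(t+T)}\theta^{1-\e}.
\end{equation}
We define $A_0$ so that $\sigma_0$ is the right side of \eqref{sig} at $t=0$. For fixed $A$ we have $\sigma'\le1$ when $h$ is small. The one-sided time derivatives of $\Psi$ satisfy
\begin{equation}\label{Psit}
\Psi_t\ge\Big(A+\frac\gamma{2\tau}\Big)\Psi .
\end{equation}

\emph{Step 1: $Z\le\Psi$ in $\overline B_r\times[-T,0)$.} By \eqref{sig},
\[
\tau^{2-\e}W=\min\{\tau^{2-\e},\theta^{1-\e}\tau^\e\}+\min\{\tau^{2-\e},\sigma\tau^{1-\e}\}\le CA^{-\e}g .
\]
So the right side of \eqref{err} is at most $C(A^{-\e}\tau^{-1}+\tau^{-\e})\Psi$. For $A$ large this is at most $\frac14\Psi_t$, by \eqref{Psit}.

On $|x|=r$ we thus have $|[\calT\phi]|\le\frac14\Psi$. There $\Psi\ge cAe^{A(t+T)}\theta^{1-\e}$, so \eqref{macro} and \eqref{sig} give $|[\phi]|\le CA^{-\e}\Psi$. Hence $Z\le\Psi$ on the parabolic boundary.

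Suppose that $Z-\Psi$ has a positive maximum in $\overline B_r\times[-T,t^*]$ for some $t^*<0$. At that point $x\ne0$, $\nabla Z=\nabla\Psi$, $\Delta Z\le\Delta\Psi$, and $Z_t$ is at least the left derivative of $\Psi$. By convexity, $(a+a')^m\le(1+s)a^m+Cs^{1-m}(a')^m$ for $a,a'\ge0$ and $0<s\le1$, and also $(\overline\varrho)^m\le\overline v$. The first equation in \eqref{Z} then yields
\[
v^0-(1+\sigma')\overline v\le C(\sigma')^{1-m}(\Delta\Psi)^m=CC_0^{1-m}\,\Psi/\tau .
\]
In the last equality we used $(q-2)m=q$ and $\gamma m=\gamma+1$, and $C$ depends only on $d$ and $m$. We fix $C_0$ so that $CC_0^{1-m}\le\gamma/8$. The second equation in \eqref{Z} gives
\[
\Psi_t\le\frac\gamma{8\tau}\Psi+C\Psi+\frac14\Psi_t ,
\]
which contradicts \eqref{Psit} for $A$ large.

\emph{Step 2: conclusion.} From now on $h$ is fixed, and constants may depend on it. Since the inequality \eqref{contra} is strict, $\overline v=0$ in $B_{r'}\times[-T,0)$ for some $r'>0$. For $|x|<r'$, Step 1 and Lemma \ref{error} give
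\[
\int_{-T}^tv^0(x,t')\,dt'\le\Psi+C|x|^q\int_{-T}^t|t'|^{-\gamma-\e}dt'\le C|x|^q\tau^{\kappa_0-\gamma}.
\]
So for small $\tau$ there is $t'\in[3t/2,t]$ with $u^0(x,t')\le C|x|^2\tau^{-1+\kappa_0/(\gamma+1)}$. The labels corresponding to $(x,2t)$ and $(x,t')$ differ by $O(|x|\tau)$. Hence \eqref{hopf} gives the same bound for $u^0(x,2t)$. That is, uniformly for $y$ near $y_0$,
\begin{equation}\label{small}
U(y,t_0-\tau)\le o(1)\,|y-y_0|^2/\tau\qquad\text{as }\tau\to0 .
\end{equation}

Let $\ell_j=2^{-j}\ell_0$ and $\tau_j=8^{-j}L\ell_0$, with $\ell_0$ small. We claim that $U=0$ in $B_{\ell_j}(y_0)$ at time $t_0-\tau_j$. For $j=0$ this holds because $S$ is $L$-Lipschitz. The step from $j$ to $j+1$ follows from \eqref{small} and Lemma \ref{finite}, applied to each label in $B_{\ell_{j+1}}(y_0)$. Since $U$ is bounded, one more use of Lemma \ref{finite} gives $S(y_0)\ge t_0-\tau_j+c\ell_j^2$. For large $j$ this exceeds $t_0=S(y_0)$. So \eqref{contra} is impossible. \hfill$\Box$

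\section{Semiconcavity implies a dichotomy}\label{s5}

Call a label $y$ \emph{non-critical} if there are a unit vector $e$ and $c>0$ such that $\partial_eS\ge c$ almost everywhere near $y$. Otherwise call it \emph{critical}. The set of critical labels is closed. We work in $B_{r_2/4}$, and $r$ denotes a small radius.

\begin{lemma}\label{close}
If $y$ is critical, then $S(y')\le S(y)+C_\e|y'-y|^{2-\e}$ for all $y'\in B_{r_2/2}$ and $\e\in(0,1)$.
\end{lemma}

\begin{proof}
It suffices to treat small distances. Suppose that $S(y+re)-S(y)>C'r^{2-\e}$ for a unit vector $e$ and a large constant $C'$. The same inequality then holds with any $z$ near $y$ in place of $y$. Let $\ell_j=2^{-j}r$ and $a_j=(S(z+\ell_je)-S(z))/\ell_j$. By \eqref{three},
\[
a_{j+1}\ge a_j-C\ell_j^{1-\e}-C\ell_j^\kappa|a_j| .
\]
For $r$ small and $C'$ large, induction gives $a_j\ge\frac34a_0-Cr^{1-\e}\ge\frac12C'r^{1-\e}$ for all $j$. Thus $y$ is non-critical.
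\end{proof}

\begin{lemma}\label{thin}
There are $\beta,C>0$ such that, if $y$ is critical, the labels in $B_r(y)$ that are critical or satisfy $S\ge S(y)$ all lie in one slab of width $Cr^{1+\beta}$.
\end{lemma}

\begin{proof}
Take $\e=\alpha/2$ and normalize $S(y)=0$. By Lemma \ref{close}, $S\le Cr^{2-\e}$ in $B_r(y)$, and $S\ge-Cr^{2-\e}$ at the labels in question. Let $\mathcal C$ be their convex hull.

Consider a segment in $B_r(y)$ with $S\ge-D_0$ at both ends, where $D_0\ge r^{2-\e}$. Suppose the minimum of $S$ on it is $-D<-D_0$. Apply \eqref{three} centered at a minimum point, with the nearer end of the segment as one of the outer points. This gives
\[
D-D_0\le Cr^{2-\e}+Cr^\kappa(D+Cr^{2-\e}),
\]
so $D\le CD_0$. By Carath\'eodory's theorem, $d$ applications of this fact show that $S\ge-Cr^{2-\e}$ on $\mathcal C$.

Suppose that $\mathcal C$ contains a ball $B_\ell(z)$. Then $U=0$ in this ball at time $-Cr^{2-\e}$. By Lemma \ref{holder}, $U\le Cr^\alpha$ in $B_r(y)$ for $|t|\le Cr$. Lemma \ref{finite} gives
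\[
-Cr^{2-\e}+c\ell^2r^{-\alpha}\le S(z)\le Cr^{2-\e},
\]
so $\ell\le Cr^{1+\alpha/4}$. The width of a convex set is at most a dimensional constant times its inradius. The lemma follows with $\beta=\alpha/4$.
\end{proof}

\section{Non-critical points are smooth}\label{s6}

\begin{theorem}\label{smooth}
If $y$ is non-critical, the free boundary point $(X(y,S(y)),S(y))$ is regular.
\end{theorem}

This point is of type two. Since $S$ is Lipschitz, a smooth change of labels preserves non-criticality. So we may assume that $y=0$ and that $\partial_dS\le-c$ near $0$.

If $s=t-S(y)>0$, then $U$ vanishes at $(y-(2s/c)e_d,\,t+s)$. By \eqref{hopf} and \eqref{lower}, near the origin,
\begin{equation}\label{linear}
c\,(t-S(y))_+\le U(y,t)\le C\,(t-S(y))_+ .
\end{equation}
We first classify the blow-ups.

\begin{proposition}\label{liou}
Let $u$ be a solution in $\R^d\times\R$ with $b=0$. Suppose that $c(t-S)_+\le u\le C(t-S)_+$, where $S$ is $L$-Lipschitz, $S(0)=0$ and $\partial_dS\le-c$. Suppose also that $u$ is non-decreasing in the space-time directions $(e,L)$ with $|e|\le1$. Then $u=|p|^{-2}(t+p\cdot x)_+$ for some $p\in\R^d$ with $|p|\le L$ and $p_d\ge c$.
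\end{proposition}

\begin{proof}
Let $w=\int_{-\infty}^tv\,dt'$. Then $\Delta w=\varrho$, $w_t=v$ and $|\nabla w|\le Lv$. The functions $v$ and $w_i$ are continuous, vanish where $u=0$, and solve
\[
\mathcal Pf:=f_t-\mu u\Delta f=0\quad\text{in }\{u>0\}.
\]
Let $T=2L+1$, so that $u(\cdot,-T)=0$ in $B_2$. Choose $M$ with $S\le-T-2$ in $B_2(Me_d)$, and let $P^*=(Me_d,-T-1)$.

\emph{Claim.} If $f\ge0$ is continuous, $\mathcal Pf=0$ in $\{u>0\}$ and $f(P^*)=1$, then $f\ge cv$ in $B_1\times(-1,1)$.

Let $\delta>0$ be small, and let $(x,t)\in\overline B_2\times[-T,1]$ satisfy $u(x,t)\ge\delta$. Join $P^*$ to $(x+Me_d,t-c\delta)$, and this point to $(x,t)$, by two segments. Along them time increases and $c\delta\le u\le C$. The interior Harnack inequality gives $f(x,t)\ge c_\delta>0$.

Fix $x_0\in B_1$, and consider in $B_1(x_0)\times(-T,1)$ the function
\[
J=M'f-\Big(2-\frac{t+T}{T+1}\Big)v+ae^t|x-x_0|^q .
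\]
If $a>0$ is small, Young's inequality shows that in $\{u>0\}$
\[
\mathcal PJ\ge\frac v{T+1}+ae^t|x-x_0|^q-Cu\,ae^t|x-x_0|^{q-2}>0 .
\]
Clearly $J\ge0$ where $u=0$, and in particular at $t=-T$. Choose $\delta$ so that $2v\le ae^{-T}$ where $u\le\delta$, and then $M'$ so that $M'c_\delta\ge2\sup v$, the supremum being over $B_2\times(-T,1)$. Then $J\ge0$ on the lateral boundary too. By the maximum principle $J\ge0$, and evaluating at $x_0$ proves the claim.

Let $\lambda_-$ and $\lambda_+$ be the infimum and supremum of $w_i/v$ over $\{u>0\}$. One of $w_i-\lambda_-v$ and $\lambda_+v-w_i$ is at least $\frac12(\lambda_+-\lambda_-)v$ at $P^*$. By the claim, the oscillation of $w_i/v$ in $B_1\times(-1,1)$ is at most $(1-c)(\lambda_+-\lambda_-)$. The hypotheses are invariant under $u\mapsto u(Rx,Rt)/R$. Letting $R\to\infty$, we find $\lambda_+=\lambda_-$.

Thus $\nabla w=p\,w_t$ for a constant vector $p$. So $\varrho$ is a function of $t+p\cdot x$, and $S=-p\cdot x$. Integrating $\varrho'=|p|^2(\varrho^m)''$ gives $|p|^2u'=1$ where $u>0$.
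\end{proof}

For a label $y$ near $0$ and a small $r>0$, consider the rescaling
\begin{equation}\label{resc}
\frac1r\,u\big(X(y,S(y)+rt)+rx,\ S(y)+rt\big).
\end{equation}
Its drift is $O(r)$ on bounded sets, with all derivatives. By \eqref{linear} and Lemma \ref{holder}, these functions are locally precompact as $r\to0$. The map $\nabla_yX$ is close to the identity near $(0,0)$. So by \eqref{cone} and \eqref{linear}, every limit satisfies the hypotheses of Proposition \ref{liou}, with uniform constants. Hence, uniformly in $y$, the rescalings \eqref{resc} approach the family of planar waves of that proposition as $r\to0$.

Any point of $\{u>0\}$ near the origin corresponds to $(0,1)$ in such a rescaling, with $r=t-S(y)\sim u$. The interior estimates then give
\[
\partial_du\ge c,\qquad|\hat\nabla^ju|\le C_ju^{1-j}\quad(j\ge1)\qquad\text{in }\{u>0\}\text{ near the origin.}
\]
So $u(x',\psi(x',z,t),t)=z$ defines a Lipschitz function $\psi$ for small $x'\in\R^{d-1}$, $z\ge0$ and $t$. The free boundary is the graph of $\psi(\cdot,0,\cdot)$, and
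\begin{equation}\label{psib}
c\le\psi_z\le C,\qquad|\hat\nabla^j\psi|\le C_jz^{1-j}\quad(j\ge1).
\end{equation}
From now on $\nabla=(\nabla',\partial_z)$. Equation \eqref{pres} becomes
\begin{equation}\label{hod}
\mathcal R(\psi):=\psi_t-\mu z^{1-\gamma}\nabla\cdot\big(z^\gamma\calF(\nabla\psi)\big)-b'\cdot\nabla'\psi+b_d+\mu z\psi_z\operatorname{div}b=0,
\end{equation}
where $b=(b',b_d)$ and $\operatorname{div}b$ are evaluated at $(x',\psi,t)$, and
\[
\calF(\nabla\psi)=\Big(\nabla'\psi,\ -\frac{1+|\nabla'\psi|^2}{\psi_z}\Big),\qquad\xi\cdot D\calF(\nabla\psi)\,\xi=\Big|\xi'-\frac{\xi_z\nabla'\psi}{\psi_z}\Big|^2+\frac{\xi_z^2}{\psi_z^2}.
\]
Thus $D\calF$ is uniformly elliptic on the convex set of gradients allowed by \eqref{psib}.

Let $Q_r=\{|x'|<r,\ 0<z<r,\ |t|<r\}$. Let $\|\cdot\|_r$ be the $L^2$ norm on $Q_r$ for the probability measure proportional to $z^{\gamma-1}dx'\,dz\,dt$. The fundamental theorem of calculus and the Cauchy--Schwarz inequality give, for $\delta<1/8$,
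\begin{equation}\label{strip}
\int_0^\delta z^{\gamma-1}g^2\,dz\le C\delta^{\kappa_0}\int_0^{1/4}\big(z^\gamma g_z^2+z^{\gamma-1}g^2\big)\,dz .
\end{equation}
The following lemma is proved in the appendix. For related estimates see \cite{DH,Ko}.

\begin{lemma}\label{lin}
Let $A_0$ be a constant value of $D\calF$, and let $\pi$ be a polynomial of degree less than $n$. Let $g$ satisfy $\int_{Q_{1/2}}(z^{\gamma-1}g^2+z^\gamma|\nabla g|^2)<\infty$ and
\[
z^{\gamma-1}g_t=\mu\nabla\cdot(z^\gamma A_0\nabla g)+z^{\gamma-1}\pi\quad\text{in }Q_{1/2}
\]
weakly, for test functions that need not vanish on $z=0$. Then $\|g\|_{C^{n+1}(Q_{1/4})}\le C(\|g\|_{1/2}+\|\pi\|_{1/2})$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{smooth}]
It suffices to bound all derivatives of $\psi$ near the origin. Fix $n\ge1$, let $s=n+\frac12$, and let $\e>0$ be small. At any free boundary point near the origin, replace $u$ by the rescaling \eqref{resc}, with a radius that depends on $n$ and $\e$ but not on the point. This changes $\psi$ by a smooth change of variables and preserves \eqref{psib}. We may then assume that $\|b\|_{C^{n+1}}\le\e^2$ and that $\|\psi-P_0\|_1\le\e$ for an affine function $P_0$ whose derivatives obey \eqref{psib}.

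\emph{Claim.} There are $\lambda\in(0,1/4)$ and $C_*$ with the following property. Let $M\geq1$, let $\e$ be small in terms of $M$, and let $r\le1$. Let $P$ be a polynomial of degree at most $n$ with $\|P-P_0\|_1\le M\e$ and $\|\psi-P\|_r\le\e r^s$. Then there is a polynomial $\tilde P$ of degree at most $n$ with $\|\tilde P\|_1\le C_*$ and
\[
\|\psi-P-\e r^s\tilde P(\cdot/r)\|_{\lambda r}\le\e(\lambda r)^s .
\]

We argue by compactness, along a sequence with $\e\to0$. The drift terms and the part of $\calF(\nabla P)$ that is not affine in $P-P_0$ are $O(\e^2)$ in $C^n$ and $C^{n+1}$ respectively. Also $z^{1-\gamma}\nabla\cdot(z^\gamma F)=z\nabla\cdot F+\gamma F_z$ does not raise the degree of a polynomial field $F$, where $F_z$ is its last component. So in $Q_r$ the residual $\mathcal R(P)$ is a polynomial of degree less than $n$ plus $O(\e^2r^n)$.

Let $g=(\psi-P)(r\,\cdot)/(\e r^s)$. Then $\|g\|_1\le1$, and
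\begin{equation}\label{geq}
z^{\gamma-1}g_t=\mu\nabla\cdot(z^\gamma A\nabla g)+z^{\gamma-1}\big(\pi+a'\cdot\nabla'g+a_1zg_z+a_2g+a_3\big)\quad\text{in }Q_1 .
\end{equation}
Here $\pi$ is a polynomial of degree less than $n$, and $a'$, $\nabla'a'$, $a_1$, $a_2$, $a_3$ tend to zero uniformly. The matrix $A$ is the average of $D\calF$ on the segment from $\nabla P$ to $\nabla\psi$. It is bounded and uniformly elliptic. By \eqref{psib} it is uniformly Lipschitz on compact subsets of $\{z>0\}$, and by interpolation it converges there to $A_0=D\calF(\nabla P_0)$, along a subsequence.

Since $g$ is Lipschitz, the flux $z^\gamma A\nabla g$ vanishes on $z=0$. So \eqref{geq} holds for test functions that need not vanish there. Testing with functions supported in $\{z>1/4\}$, and moving all derivatives off $g$, shows that $\|\pi\|_1\le C$. Next we test with $g$ times the square of a cutoff, and integrate the term $a'\cdot\nabla'g$ by parts. This gives $\int_{Q_{3/4}}z^\gamma|\nabla g|^2\le C$.

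By interior regularity and \eqref{strip}, a subsequence of $g$ converges in $\|\cdot\|_{1/2}$. The limit $g_\infty$ satisfies the hypotheses of Lemma \ref{lin}, with bounds independent of $M$ and $\lambda$. Its Taylor polynomial $\tilde P$ of degree $n$ satisfies $\|g_\infty-\tilde P\|_\lambda\le C\lambda^{n+1}\le\frac12\lambda^s$ if $\lambda$ is small. This proves the claim.

We apply the claim with $r=1,\lambda,\lambda^2,\dots$, starting from $P_0$. At scale $r$ the coefficients change by $O(C_*\e r^{1/2})$, which is summable. So one value of $M$ serves for all steps. Thus for every $r\le1$ there is a polynomial $P$ of degree at most $n$, with bounded coefficients, such that $\|\psi-P\|_r\le Cr^s$.

On $Q_r\cap\{z>r/4\}$ we interpolate between this bound and \eqref{psib}, the latter with a large number of derivatives. For each $j$ we obtain
\[
|\hat\nabla^j(\psi-P)|\le Cr^{1-j+(s-1)/2}.
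\]
The right side is bounded if $n\ge2j$. Since $n$, $r$ and the base point are arbitrary, all derivatives of $\psi$ are bounded. As $c\le\psi_z\le C$, the point is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Use the setting \eqref{setting}, in which the zero set at time $0$ is $\{S\ge0\}$. If the label $0$ is non-critical, the point is regular by Theorem \ref{smooth}, and the density in \eqref{dens} is $1/2$. If it is critical, Lemma \ref{thin} gives the slab. The density is then zero, so the point is not regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Regularity is an open condition, and the dimension bounds are local. By Theorem \ref{smooth}, the points of $\Sigma$ near the origin have critical labels. Let $\Sigma'$ be the set of these labels.

Fix $\delta>0$. By Lemma \ref{thin}, for small $r$ and $y\in\Sigma'$, the set $\Sigma'\cap B_r(y)$ is covered by $C\delta^{1-d}$ balls of radius $\delta r$ centered on $\Sigma'$. Iterating, with $\delta$ small, we cover $\Sigma'$ by $C_\e r^{1-d-\e}$ such balls of radius $r$, for any $\e>0$. As $S$ is Lipschitz, $\dim\Sigma\le d-1$.

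The remaining assertions follow by a slicing argument as in \cite{FRS1}. By Lemma \ref{close}, the values of $S$ on the part of $\Sigma'$ in one of these balls lie in an interval of length $C_\e r^{2-\e}$. Hence $\dim S(\Sigma')\le(d-1)/2$. Let $n_r(t)$ be the number of these intervals that contain $t$. Then $\int n_r\,dt\le C_\e r^{3-d-2\e}$. By Fatou's lemma, $\liminf_{j}r_j^{d-3+3\e}n_{r_j}(t)=0$ for almost every $t$, where $r_j=2^{-j}$. The set $\Sigma'\cap\{S=t\}$ is covered by $n_r(t)$ balls of radius $r$, so its dimension is at most $d-3+3\e$.
\end{proof}

\section{Traveling waves and examples of singularities}\label{s7}

Write $x=(x_1,x')$, and let $a\in C^\infty(\R^{d-1})$ be a shear. The profile $p$ of a wave $p(x_1+c_0t,x')$ is a stationary solution of \eqref{pres} with $b=-(c_0+a(x'))e_1$, that is,
\begin{equation}\label{tw}
(m-1)p\Delta p+|\nabla p|^2=(c_0+a(x'))\,\partial_1p .
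\end{equation}
For periodic $a$ and $c_0+a>0$, Lipschitz profiles are constructed in \cite{MNR}. They satisfy $\{p>0\}=\{x_1>\mathcal I(x')\}$, where $\mathcal I$ is bounded and upper semicontinuous; see also \cite[Theorem 1]{M}.

\begin{theorem}\label{wave}
Let $c_0+a>0$, and let $p$ be a solution of \eqref{tw} in $\R^d$ that vanishes in a half-space $\{x_1<-R\}$. Then every free boundary point is regular, and $\partial_1p>0$ on the free boundary. In particular, for the waves of \cite{MNR} the function $\mathcal I$ is $C^\infty$.
\end{theorem}

\begin{proof}
The streamlines are $X(y,t)=y+t(c_0+a(y'))e_1$. Backward in time they enter $\{x_1<-R\}$, so every free boundary point is of type two. Since $p$ does not depend on time,
\[
S(y+se_1)=S(y)-\frac s{c_0+a(y')}.
\]
So every label is non-critical, and Theorem \ref{smooth} applies. On the free boundary, \eqref{tw} reads $(c_0+a)\partial_1p=|\nabla p|^2>0$. Hence the free boundary is locally a smooth graph over $x'$.
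\end{proof}

We close with two examples. The first is of the kind given in \cite[Section 7]{KZ}. Let $d=2$ and $b=-\nabla(x_1x_2)$. Then $u=(x_1x_2)_+$ is a stationary solution, because $\varrho(\nabla u+b)=0$. Its zero set has density $1/2$ at the origin, where the free boundary is a cross. So Theorem \ref{T3} needs the point to be of type two.

For the second, let $b=0$. Take $u=(|x_1|+t)_+$ for $t\le0$, and continue it as a solution for $t>0$. Two planar fronts collide at time $0$, and $\Sigma=\{x_1=0,\ t=0\}$. So the bound $d-1$ in Theorem \ref{T4} cannot be lowered.

\appendix
\section{Proof of Lemma \ref{lin}}

We have $A_0\xi=(\xi',\,a_0\xi_z+a'\cdot\xi')$ with $a_0>0$. We call derivatives in $(x',t)$ tangential. The tangential derivatives of a solution solve an equation of the same form. The bounds below hold on successively smaller cylinders.

Suppose first that all tangential derivatives of $g$ lie in $L^2(z^{\gamma-1})$. The weak formulation says that the flux vanishes at $z=0$. Integrating in $z$, we get
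\begin{equation}\label{ode}
a_0g_z+a'\cdot\nabla'g=\int_0^1s^{\gamma-1}F(x',sz,t)\,ds,\qquad F=\gamma(g_t-\pi)-z\Delta'g .
\end{equation}
By the Sobolev embedding in $(x',t)$ and the Cauchy--Schwarz inequality, the right side and its tangential derivatives are $O(z^{-\gamma/2})$.

Suppose they are $O(z^{-j})$ with $0\le j\le\gamma/2$. Integrate \eqref{ode} along lines with direction $(a',a_0)$, starting from a small fixed height where interior estimates apply. This shows that $g$ and its tangential derivatives are $O(z^{-j'})$, where $j'=(j-\frac12)_+$. The right side of \eqref{ode} then has the same bound. After finitely many steps all tangential derivatives are bounded. Differentiating \eqref{ode} in $z$ bounds the remaining derivatives by induction.

In particular, mollifications of $g$ in $(x',t)$ are smooth up to $z=0$. So it remains to bound the tangential derivatives of a smooth solution in $L^2(z^{\gamma-1})$ by $B:=\|g\|_{1/2}+\|\pi\|_{1/2}$.

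Let $\partial$ be a first-order tangential derivative, and let $\frac13\le r<R\le\frac25$. On $Q_r\cap\{z<\delta\}$ we use \eqref{strip} and the energy inequality for $\partial g$. On $Q_r\cap\{z\ge\delta\}$ we use interior estimates for $g$. This gives
\[
\|\partial g\|_r\le\frac{C\delta^{\kappa_0/2}}{R-r}\big(\|\partial g\|_R+B\big)+C\delta^{-C}B .
\]
Choose $\delta$ so that the first factor is at most $1/2$. Then $\|\partial g\|_r\le\frac12\|\partial g\|_R+C(R-r)^{-C}B$. The standard iteration over the radii yields $\|\partial g\|_{1/3}\le CB$. Higher tangential derivatives are bounded by repeating the argument. \hfill$\Box$

\end{document}
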